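\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rf}[1]{{(\ref{#1})}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\rest}{{\lfloor}}
\newcommand{\wh}[1]{{\widehat{#1}}}
\newcommand{\wt}[1]{{\widetilde{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Uniform measures and algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the support of every $n$-uniform measure $\mu$ in $\R^d$ contains an $n$-dimensional
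real algebraic set $A$ such that $\mu(B(0,r)\setminus A)=o(r^n)$ as $r\to\infty$. There is no restriction
on $n$ or $d$. The whole support is algebraic if it is a connected manifold, if its tangent cone at
infinity has an isolated singularity, or if $d=n+2$. In the last case its degree is at most $8$.
We also construct a smooth uniformly distributed surface in $\R^4$ which is asymptotic to the light
cone. It shows that these results do not extend to uniformly distributed measures.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<n<d$ be integers. A non-zero Radon measure $\mu$ in $\R^d$ is called uniformly distributed if
$\mu(B(x,r))$ is the same for all $x\in\supp\mu$, for each $r>0$. It is called $n$-uniform if moreover,
for some $c_0>0$,
\begin{equation}\label{equnif}
\mu(B(x,r))=c_0\,r^n\qquad\mbox{for all $x\in\supp\mu$ and all $r>0$.}
\end{equation}

Uniform measures arise as the blow-ups of measures which have a density. Their study is the core of
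Preiss' rectifiability theorem \cite{Pr} and of Tolsa's proof that the weak constant density
condition implies uniform rectifiability \cite{To}. Preiss showed that for $n=1,2$ they are flat, that
is, multiples of $\HH^n$ on an $n$-plane. Kowalski and Preiss \cite{KoP} showed that for $n=d-1$ the only
other example, up to isometries and constant factors, is $\HH^n$ on $X\times\R^{n-3}$, where
$$X=\{(w,v)\in\R^3\times\R:\,|w|=|v|\}$$
is the light cone. Nimer \cite{Ni2} found further conical $3$-uniform measures in higher codimension.

All these examples are supported on algebraic sets. This is no accident for conical measures, whose
supports are always algebraic (see \cite{Ni1}). But it is not known whether every uniform measure is
a translate of a conical one. For general $n$ and $d$, the known structure is the following. The support is
a real analytic variety, by Kirchheim and Preiss \cite{KiP}. It has big pieces of Lipschitz graphs, by
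Tolsa \cite{To}. Its singular set has dimension at most $n-3$, by Nimer \cite{Ni1}. As pointed out
in \cite{To}, analyticity is hard to use in a quantitative way. Indeed, it is a local property, which does not
restrict the behavior of the support near infinity. Kirchheim and Preiss also proved that a uniformly
distributed measure with bounded support lives on an algebraic set, but an $n$-uniform measure never has
bounded support.

In this paper we obtain an algebraic structure in all dimensions and codimensions. Recall from \cite{Pr}
that an $n$-uniform measure $\mu$ has a unique tangent measure $\lambda$ at infinity, which is $n$-uniform and
conical. We say that a point of $\supp\lambda$ is singular if $\lambda$ has no flat tangent measure at that point.

\begin{theorem}\label{teomain}
Let $\mu$ be an $n$-uniform measure in $\R^d$, with tangent measure $\lambda$ at infinity. There is a real
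algebraic set $A\subset\supp\mu$ of dimension $n$ with the following properties:
\begin{itemize}
\item[(a)] $\mu(B(0,r)\setminus A)=o(r^n)$ as $r\to\infty$.
\item[(b)] If a connected, relatively open subset $M$ of $\supp\mu$ is a topological $n$-manifold, then either
$M\subset A$ or $\mu(M\cap A)=0$.
\item[(c)] If $x_j\in\supp\mu\setminus A$, $|x_j|\to\infty$ and $x_j/|x_j|\to y$, then $y$ is a singular point of
$\lambda$.
\end{itemize}
\end{theorem}

So $\supp\mu\setminus A$ can go to infinity only along a cone of dimension at most $n-3$.

\begin{coro}\label{coromain}
Let $\mu$ be an $n$-uniform measure in $\R^d$. Then $\supp\mu$ is a real algebraic set in each of the following
cases:
\begin{itemize}
\item[(a)] $\supp\mu$ is a connected topological $n$-manifold.
\item[(b)] The tangent measure of $\mu$ at infinity has no singular points other than the origin.
\end{itemize}
\end{coro}

Preiss' analysis of the moments of $\mu$ yields a sequence of polynomials which vanish on $\supp\mu$.
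The difficulty is that their common zero set might have dimension larger than $n$. For instance, it might be a
thin tube around $\supp\lambda$, with $\supp\mu$ winding inside it. To exclude this, we first show that the
coefficients in the expansion of $\mu$ at infinity, which in principle are only functionals on polynomials, are
tempered distributions. This uses a division theorem of H\"ormander, and it allows us to transfer information
from very large to very small scales. At small scales, the thickness of the tube appears as a variance which
has to vanish. The last step can be seen as a version, for an arbitrary cone and to all orders, of Preiss'
proof that a uniform measure which is flat at infinity is flat.

In codimension two, the first case not covered by \cite{KoP}, a direct argument gives more.

\begin{theorem}\label{teocodim2}
Let $\mu$ be a non-flat $n$-uniform measure in $\R^{n+2}$. There are two polynomials of degrees $2$ and $4$,
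with no common factor, such that $\supp\mu$ is a union of irreducible components of their common zero set. In
particular, $\supp\mu$ is an algebraic set of degree at most $8$.
\end{theorem}

The theorem of Kirchheim and Preiss holds for all uniformly distributed measures. The preceding
results do not, as the next example shows.

\begin{theorem}\label{teoexample}
Let $S=\{(w,v)\in X:\,v\in\Z+\frac12\}$ and $\sigma=\HH^2\rest S$. Then
$$\sigma(B(x,r))=\pi\sum_{j\in\Z}\,(r^2-2j^2)_+\qquad\mbox{for all $x\in S$ and all $r>0$.}$$
Thus $\sigma$ is uniformly distributed. Its support is a smooth surface, its tangent measure at infinity is a
multiple of $\HH^3\rest X$, and every algebraic set of dimension $2$ has finite $\sigma$-measure.
\end{theorem}

The surface $S$ is a union of disjoint spheres with unbounded radii, and yet it has the same ball function as a family
of equally spaced parallel planes. We have not found in the literature any other uniformly distributed measure
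with smooth support and a non-flat tangent at infinity. See \cite{LP} and \cite{EG} for recent work on
uniformly distributed and locally uniform measures.

These results fall short of a classification of uniform measures, which remains open. Also, we do not prove that
$\supp\mu$ is algebraic in full generality. Our arguments do not exclude transcendental pieces which have zero density at
infinity and run along the singular directions of $\lambda$.

\section{Preliminaries}

The letters $c$, $C$, $L$, $N$ denote constants which may change at each occurrence and may depend on $\mu$.
Algebraic sets are real unless stated otherwise. For the basic facts about algebraic and semialgebraic sets we
refer to \cite{BCR}.

\subsection{Uniform measures}

Until the end of Section \ref{seccodim2}, $\mu$ is an $n$-uniform measure in $\R^d$ and $\Sigma=\supp\mu$. We assume
that $0\in\Sigma$, and we multiply $\mu$ by a constant so that
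\begin{equation}\label{eqgauss}
u(x,t):=\int e^{-|x-z|^2/2t}\,d\mu(z)=t^{n/2}\qquad\mbox{for all $x\in\Sigma$ and all $t>0$.}
\end{equation}
If $x\notin\Sigma$, then $u(x,t)=o(t^{n/2})$ as $t\to0$. So \rf{eqgauss} characterizes the points of $\Sigma$.

For $\ve>0$ we set $\mu_\ve(E)=\ve^n\mu(\ve^{-1}E)$ and $\Sigma_\ve=\ve\Sigma$. As $\ve\to0$, the measures $\mu_\ve$
converge weakly to $\lambda$, and the sets $\Sigma_\ve$ converge locally in Hausdorff distance to
$\Lambda:=\supp\lambda$. The measures $\mu_\ve$ and $\lambda$ satisfy \rf{eqgauss} on their own supports.

\begin{theorem}\label{teoknown}
The following holds:
\begin{itemize}
\item[(a)] $\Sigma$ is the zero set of a real analytic function, and $\mu=c\,\HH^n\rest\Sigma$.
\item[(b)] If $\Lambda$ is contained in an $n$-plane, then $\mu$ is flat.
\item[(c)] There are $\delta_0,\kappa_0>0$ such that, if $x\in\Sigma$ and $\Sigma\cap B(x,r)$ lies within distance
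$\delta_0r$ of an $n$-plane, then $\Sigma\cap B(x,\kappa_0r)$ is contained in a relatively open subset of $\Sigma$
homeomorphic to $\R^n$.
\end{itemize}
\end{theorem}

Statement (a) is from \cite{KiP}, and (b) is from \cite{Pr} (see \cite[Theorem 2.4]{To}). For (c), by
\cite[Lemma 3.7]{To} the set $\Sigma$ is bilaterally close to planes at all the smaller scales near $x$, so that
Reifenberg's topological disk theorem \cite{Re} applies.

\begin{lemma}\label{lemprop}
If $Y\subset\R^d$ is an irreducible algebraic set of dimension $n$ and $\mu(Y)>0$, then $Y\subset\Sigma$.
\end{lemma}

\begin{proof}
For each $t$, the function $u(\cdot,t)-t^{n/2}$ extends to an entire function in $\C^d$. It vanishes on a subset of
positive $\HH^n$ measure of the regular part of $Y$, and hence on an open piece of it. So it vanishes on an open
piece of the complexification of $Y$. This is irreducible, and thus the function vanishes on all of it.
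\end{proof}

\subsection{The moments of $\mu$}

For $m\geq0$, consider the homogeneous polynomial
$$b_m^\ve(x)=\frac1{m!}\int(x\cdot z)^m\,e^{-|z|^2/2}\,d\mu_\ve(z),$$and let $E_m$ be the homogeneous part of degree $m$ of $e^{|x|^2/2}$. The next result is Theorem 3.6 of \cite{Pr} (see also
\cite[Chapter 7]{DeL}). In the notation there, $b_{m,s}=\ve^mb_m^\ve$ for $s=\ve^2/2$.

\begin{theorem}\label{teopreiss}
For each $m$ there is an asymptotic expansion
$$b_m^\ve\sim\sum_{i\geq0}\ve^i\,g_{i,m}\qquad\mbox{as $\ve\to0$,}$$
where $g_{i,m}$ is a homogeneous polynomial of degree $m$, which is zero if $i+m$ is odd. For each $q\geq0$,
the polynomial
$$G_q=\sum_{i+m=2q}g_{i,m}-E_{2q}$$
vanishes on $\Sigma$.
\end{theorem}

No bound for $g_{i,m}$ in terms of $m$ is asserted here. A direct computation gives
$\ve\,\partial_\ve b_m^\ve=(n+m)\,b_m^\ve-\Delta b_{m+2}^\ve$. Comparing the expansions, we get
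\begin{equation}\label{eqheat}
\Delta g_{i,m+2}=(n+m-i)\,g_{i,m}.
\end{equation}

\subsection{Division of polynomials}

We use the Fischer scalar product $\langle P,R\rangle=P(\partial)R(0)$ and its norm $\|\cdot\|$. If $P$ is homogeneous of
degree $m$, then
\begin{equation}\label{eqfischer}
|P(x)|\leq\|P\|\,\frac{|x|^m}{\sqrt{m!}}\qquad\mbox{and}\qquad
\langle P,b_m^\ve\rangle=\int P(z)\,e^{-|z|^2/2}\,d\mu_\ve(z).
\end{equation}
Also, the mean of $|P|^2$ on the unit sphere of $\C^d$ equals $\frac{(d-1)!}{(m+d-1)!}\|P\|^2$. Multiplication by
a fixed polynomial increases $\|P\|$ at most by a factor $C(1+m)^L$, and $\|E_m\|\leq C(1+m)^d$.

\begin{lemma}\label{lemdiv}
Let $P_1,\ldots,P_r$ be homogeneous polynomials. There are $C,L$ such that every homogeneous polynomial $v$ of degree
$m$ in the ideal that they generate can be written as $v=\sum_aP_aA_a$, with $A_a$ homogeneous of degree
$m-\deg P_a$ and $\|A_a\|\leq C(1+m)^L\|v\|$.
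\end{lemma}

\begin{proof}
By \cite[Theorem 7.6.11]{Ho}, applied with the Lipschitz plurisubharmonic weight $|z|$, there are entire
functions $A_a$ such that $v=\sum_aP_aA_a$ and
$$\int_{\C^d}|A_a|^2\,e^{-|z|}\,(1+|z|^2)^{-N}\leq C\int_{\C^d}|v|^2\,e^{-|z|},$$
with $C,N$ independent of $v$. Replace $A_a$ by its homogeneous part of degree $m-\deg P_a$. This preserves the
identity and, by orthogonality, the inequality. In polar coordinates, both radial integrals equal $(2m)!$ up to
powers of $1+m$. This gives the required bound, and it only remains to take real parts.
\end{proof}

\subsection{Semialgebraic functions}

Let $Z$ be an irreducible algebraic set. We say that a property holds for generic $y\in Z$ if it holds outside a
proper algebraic subset of $Z$. Any semialgebraic subset of $Z$ of smaller dimension is contained in such a subset.
We will use the following standard facts (see \cite{BCR} and \cite[Section 4]{DM}).
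\begin{itemize}
\item[(S1)] A real valued semialgebraic function of $\tau\in(0,1]$ has a convergent Puiseux expansion at $0$. In particular,
it is $O(\tau^{-N})$ for some $N$.
\item[(S2)] Let $\Phi(y,\ve)\geq0$ be a semialgebraic function, defined for generic $y\in Z$ and $0<\ve\leq1$. After
removing a proper algebraic subset, $Z$ splits into finitely many relatively open sets, and for each of them there is
$k\in{\mathbb Q}\cup\{\infty\}$ such that $\Phi(y,\ve)\approx\ve^k$ for small $\ve$, locally uniformly in $y$. Here
$\ve^\infty=0$.
\end{itemize}
We call the least of these exponents the order of $\Phi$.

\section{The expansion of a uniform measure at infinity}

\subsection{Polynomial bounds for the coefficients}

Let $I$ be the ideal of all the polynomials which vanish on $\Sigma$. Let $J$ be the ideal generated by their leading
forms, and $J_m$ its homogeneous part of degree $m$.

\begin{lemma}\label{lembound}
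For each $i$ there are $C_i,N_i$ such that $\|g_{i,m}\|\leq C_i(1+m)^{N_i}$ for all $m$.
\end{lemma}

\begin{proof}
Choose finitely many elements of $I$ whose leading forms generate $J$, and let $D$ be their maximal degree. We apply Lemma
\ref{lemdiv} to these forms, and then we replace each form by the corresponding element of $I$. In this way, to each
$v\in J_m$ we associate a polynomial
\begin{equation}\label{eqlift}
\wt v=v+v_{m-1}+\cdots+v_{m-D}\in I,\qquad\|v_{m-l}\|\leq C(1+m)^L\|v\|,
\end{equation}
with $v_{m-l}$ homogeneous of degree $m-l$.

We argue by induction on $i$. Call a polynomial moderate if its norm is bounded by $C(1+m)^N$, with $C,N$ independent of
$m$. Suppose that $g_{i',m}$ is moderate for all $i'<i$. We may assume that $i+m=2q$ is even.

Let $v\in J_m$. The polynomial $v+\sum_l\ve^lv_{m-l}$ vanishes on $\Sigma_\ve$. So, by \rf{eqfischer},
$$\langle v,b_m^\ve\rangle+\sum_{l=1}^D\ve^l\,\langle v_{m-l},b_{m-l}^\ve\rangle=0.$$
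Taking the coefficient of $\ve^i$, we obtain
$$\langle v,g_{i,m}\rangle=-\sum_{1\leq l\leq\min(i,D)}\langle v_{m-l},\,g_{i-l,m-l}\rangle.$$
By \rf{eqlift} and the induction hypothesis, the orthogonal projection of $g_{i,m}$ onto $J_m$ is moderate.

For the projection onto the orthogonal complement of $J_m$ we use that $G_q\in I$. If $i=0$, then $g_{0,m}-E_m\in J_m$
and we are done. If $i\geq1$, the homogeneous parts of $G_q$ of degrees $2q,\ldots,m+1$ are
$$g_{0,2q}-E_{2q},\quad g_{1,2q-1},\quad\ldots,\quad g_{i-1,m+1},$$
and they are moderate. The first one, which we call $v$, belongs to $J$. Then $G_q-\wt v$ belongs to $I$, has degree at most
$2q-1$, and differs from $G_q$ by a moderate polynomial. After $i$ steps of this kind we get an element of $I$ of degree at
most $m$, whose part of degree $m$ is $g_{i,m}+w$ with $w$ moderate. Thus $g_{i,m}+w\in J_m$, and so the projection of $g_{i,m}$ onto
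the orthogonal complement of $J_m$ is moderate too.
\end{proof}

\subsection{The coefficients are distributions}

By Lemma \ref{lembound}, \rf{eqfischer} and Cauchy-Schwarz, $g_i=\sum_mg_{i,m}$ is an entire function, and
$|g_i(x)|\leq C(1+|x|)^Ne^{|x|^2/2}$ in $\R^d$, with $C,N$ depending on $i$. We set
$$u_i(x,t)=t^{(n-i)/2}\,e^{-|x|^2/2t}\,g_i(x/\sqrt t).$$

\begin{lemma}\label{lemdistr}
For each $i$ there is a tempered distribution $\mu^{(i)}$ in $\R^d$ such that
$$u_i(x,t)=\bigl(\mu^{(i)},\,e^{-|x-\cdot|^2/2t}\bigr)\qquad\mbox{for all $x\in\R^d$, $t>0$.}$$
We have $\mu^{(0)}=\lambda$ and, for every polynomial $R$,
\begin{equation}\label{eqmoments}
\int R\,e^{-|z|^2/2}\,d\mu_\ve\sim\sum_{i\geq0}\ve^i\,\bigl(\mu^{(i)},\,R\,e^{-|z|^2/2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \rf{eqheat}, $\Delta g_i=(n-i)g_i+x\cdot\nabla g_i$. This means that $U=(2\pi t)^{-d/2}u_i$ solves
$\partial_tU=\frac12\Delta U$. Also, $|U(x,t)|\leq Ct^{-N}(1+|x|)^N$ for $0<t\leq1$. A solution with these bounds is the heat
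extension of a tempered distribution \cite{Ma}. Indeed, for a Schwartz function $\phi$, all the $t$-derivatives of
$\int U\phi\,dx$ are $O(t^{-N})$ with the same $N$. So this integral has a limit as $t\to0$, which is bounded by a seminorm
of $\phi$.

The Taylor coefficients at $0$ of $g_i(x)=(\mu^{(i)},e^{x\cdot z-|z|^2/2})$ give \rf{eqmoments}. The functions
$R\,e^{-|z|^2/2}$ are dense in the Schwartz class, and thus $\mu^{(0)}=\lambda$.
\end{proof}

We denote by $\wh\mu$ the formal power series $\sum_i\ve^i\mu^{(i)}$. It can be multiplied by, and tested against, smooth functions
which depend smoothly on $\ve$, by expanding them in Taylor series in $\ve$. We do not claim that $\wh\mu$ is an asymptotic expansion of
$\mu_\ve$ in the sense of distributions. The next lemma is the only link between them that we will need.

\begin{lemma}\label{lemlink}
Let $P(z,\ve)$ be a polynomial and let $\kappa\geq0$ be a real number. Suppose that
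$|P(z,\ve)|\leq C\ve^\kappa(1+|z|)^N$ for $z\in\Sigma_\ve$, $0<\ve\leq1$. Then the formal series $P\wh\mu$ has no terms
of order smaller than $\kappa$. The measures $\ve^{-\kappa}P\mu_\ve$ converge weakly to the coefficient of $\ve^\kappa$ in
$P\wh\mu$, which is $0$ if $\kappa\notin\Z$. This limit has a locally bounded density with respect to $\lambda$.
\end{lemma}

\begin{proof}
For every polynomial $R$, the integral $\int PR\,e^{-|z|^2/2}d\mu_\ve$ is $O(\ve^\kappa)$. By \rf{eqmoments}, its expansion is
$(P\wh\mu,R\,e^{-|z|^2/2})$. The first two assertions follow from the density of the functions $R\,e^{-|z|^2/2}$, since the
measures $\ve^{-\kappa}P\mu_\ve$ have uniform polynomial growth. The last one holds because $\mu_\ve\to\lambda$.
\end{proof}

Finally we record the identity given by the polynomials $G_q$. Set
$$Q_q(z,\ve)=\sum_{j=0}^q\frac{(-|z|^2/2)^j}{j!}\,\ve^{2(q-j)}\,G_{q-j}(z/\ve).$$
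This is a polynomial in $(z,\ve)$, homogeneous of degree $2q$, and $Q_q(\cdot,1)\in I$. From the definitions,
\begin{equation}\label{eqformal}
t^{-n/2}\sum_{i\geq0}\ve^i\,u_i(z,t)-1=\sum_{q\geq1}t^{-q}\,Q_q(z,\ve).
\end{equation}
This is an identity of formal power series in $\ve$. By Lemma \ref{lembound}, the coefficient of each $\ve^i$ is an entire function of
$(z,1/t)$. So \rf{eqformal} holds for all $t>0$, no matter how small.

\section{Uniform measures are algebraic at infinity}

\subsection{The fibers of the Zariski closure}

Let $V\subset\R^d$ be the zero set of $I$, that is, the Zariski closure of $\Sigma$. We write
$$V_\ve=\ve V,\qquad\VV=\{(z,\ve):\,0<\ve\leq1,\ z\in V_\ve\}.$$
The polynomials $Q_q$ vanish on $\VV$. By \rf{eqformal} and the characterization \rf{eqgauss} for $\lambda$, the common zero set of the
polynomials $Q_q(\cdot,0)$ is $\Lambda$. So $\Lambda$ is algebraic, and every limit point of $V_\ve$ as $\ve\to0$ belongs to $\Lambda$.
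Since $\lambda$ is $n$-uniform, $\Lambda$ has dimension $n$, and its semialgebraic subsets of smaller dimension are $\lambda$-null.

Fix an irreducible component $Z$ of $\Lambda$ of dimension $n$. Choose a polynomial $h_0$, not identically zero on $Z$, which vanishes on
the singular locus of $Z$ and on the other components of $\Lambda$. Then $Z_0=\Lambda\setminus\{h_0=0\}$ is an $n$-dimensional submanifold.
Take a semialgebraic tubular neighborhood of $Z_0$, made up of closed normal disks $D_y$, $y\in Z_0$, with continuous radii and
$D_y\cap\Lambda=\{y\}$. We consider the fibers
$$F_{y,\ve}=V_\ve\cap D_y.$$
They shrink to $y$ as $\ve\to0$, locally uniformly in $y$. For generic $y$ they are non-empty if $\ve$ is small. Otherwise, by (S2), some
open set which meets $\Lambda$ would be disjoint from $\Sigma_\ve$ for all small $\ve$. Our objective is the following.

\begin{lemma}\label{lemfiber}
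For generic $y\in Z$, the fiber $F_{y,\ve}$ is a single point for small $\ve$, locally uniformly in $y$.
\end{lemma}

We say that a polynomial map $p=(p_1,\ldots,p_{d-n})$ of $(z,\ve)$ is admissible if $p(\cdot,0)$ vanishes on $Z$ and its differential has rank
$d-n$ at generic points of $Z$. Such maps exist. We let $k(p)$ be the order of the function
$$\Phi_p(y,\ve)=\max_{z\in F_{y,\ve}}|p(z,\ve)|,$$
where the maximum over the empty set is $0$. Since $\Phi_p\to0$ as $\ve\to0$, we have $k(p)>0$.

\begin{lemma}[Improvement lemma]\label{lemimprove}
Let $p$ be admissible, with $k(p)<\infty$. Then $k(p)$ is an integer, and there is an admissible $p'$ with $k(p')>k(p)$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{lemfiber}]
By Lemma \ref{lemimprove}, there are admissible maps $p$ with $k(p)$ arbitrarily large or infinite. For generic $y$ and small $\ve$, the map
$p(\cdot,\ve)$ is bilipschitz near $y$ in $D_y$. So $\diam F_{y,\ve}\lesssim\Phi_p(y,\ve)$. Hence the semialgebraic function
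$\diam F_{y,\ve}$ has infinite order, and the lemma follows from (S2).
\end{proof}

\subsection{Proof of the improvement lemma}

Let $k=k(p)$. Choose a polynomial multiple $h$ of $h_0$, not identically zero on $Z$, which vanishes on the exceptional set given by (S2) for
$\Phi_p$ and at the points of $Z$ where the rank of $p(\cdot,0)$ is not maximal. Denote $Z_h=Z\setminus\{h=0\}$.

The function $\ve^{-k}p$ is bounded on $\VV$ near each point $(z,\ve)$ with $h(z)\neq0$ and $0\leq\ve\leq1$. Thus
$$\tau\longmapsto\sup\bigl\{\ve^{-k}|p(z,\ve)|:\,(z,\ve)\in\VV,\ |h(z)|\geq\tau,\ |z|\leq1/\tau\bigr\}$$
is a finite semialgebraic function, and it is $O(\tau^{-N})$ by (S1). We replace $p$ by $h^{N+1}p$, which is admissible and has the same order.
So we may assume that
\begin{equation}\label{eqglobal}
|p(z,\ve)|\leq C\ve^k(1+|z|)^L\qquad\mbox{on $\VV$.}
\end{equation}
By Lemma \ref{lemlink}, for every multi-index $\alpha$,
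\begin{equation}\label{eqorder}
\mbox{$p^\alpha\wh\mu$ has no terms of order smaller than $k|\alpha|$.}
\end{equation}
By the same lemma, there are locally bounded functions $\psi_a$, $\Psi_{ab}$ such that
\begin{equation}\label{eqpsi}
\ve^{-k}p_a\,\mu_\ve\to\psi_a\,\lambda,\qquad\ve^{-2k}p_ap_b\,\mu_\ve\to\Psi_{ab}\,\lambda,
\end{equation}
and these limits are the coefficients of $\ve^k$ in $p_a\wh\mu$ and of $\ve^{2k}$ in $p_ap_b\wh\mu$. As $\mu_\ve\geq0$, the matrix
$(\Psi_{ab}-\psi_a\psi_b)$ is positive semidefinite $\lambda$-a.e. Notice that $\psi=0$ if $k\notin\Z$.

For $y\in Z_h$, let $\gamma(y)=(\gamma_{ab}(y))$ be the inverse of the Gram matrix of the gradients $\nabla_zp_a(y,0)$. It is positive definite
and its entries are rational functions. We denote by $|\cdot|_\gamma$ the associated norm in $\R^{d-n}$, and we consider the quadratic polynomial in
$\eta\in\R^{d-n}$
\begin{equation}\label{eqvar}
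\begin{split}
\Pi_y(\eta)&=\sum_{a,b}\gamma_{ab}\,\bigl(\eta_a\eta_b-2\eta_a\psi_b+\Psi_{ab}\bigr)\\
&=|\eta-\psi|_\gamma^2+\sum_{a,b}\gamma_{ab}\,(\Psi_{ab}-\psi_a\psi_b).
\end{split}
\end{equation}
The last sum is non-negative. We are going to show that $\Pi_y$ vanishes at every limit point of $\ve^{-k}p$ on $F_{y,\ve}$.

First we linearize the equations $Q_q=0$ in the fibers. Write $\ve=\tau^l$ and $\ve^k=\tau^j$, with positive integers $l,j$. For $y\in Z_h$ and
small $(w,\ve)$, let $\zeta(y,w,\ve)$ be the point of $D_y$ near $y$ where $p(\cdot,\ve)=w$. The normal space at $y$ is spanned by the gradients
$\nabla_zp_a(y,0)$. So, by the implicit function theorem, $\zeta$ is real analytic, and its Taylor coefficients in $(w,\ve)$ are rational functions of $y$ with no
poles in $Z_h$. Since $3j\geq2j+1$, for bounded $\eta$ we have
\begin{equation}\label{eqtaylor}
Q_q\bigl(\zeta(y,\tau^j\eta,\tau^l),\tau^l\bigr)=\sum_{|\alpha|\leq2}Q_{q,\alpha}(y,\tau)\,\eta^\alpha+O(\tau^{2j+1}),
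\end{equation}
where $Q_{q,\alpha}$ is a polynomial in $\tau$ with coefficients in the field $\R(Z)$ of rational functions on $Z$. Consider the system
\begin{equation}\label{eqsystem}
\sum_{|\alpha|\leq2}Q_{q,\alpha}(y,\tau)\,m_\alpha(y,\tau)\equiv0\pmod{\tau^{2j+1}},\qquad q=1,2,\ldots,
\end{equation}
whose unknowns $m_\alpha$ are polynomials in $\tau$ of degree at most $2j$ with coefficients in $\R(Z)$. This is a linear system over $\R(Z)$ with
finitely many unknowns, and so it is equivalent to a finite subsystem. Fix a basis $m^1,\ldots,m^s$ of its solutions. For generic $y$, the values
$m^1(y,\cdot),\ldots,m^s(y,\cdot)$ span the real solutions of the subsystem evaluated at $y$.

We regard $m^r(y,0)$ as the linear functional $\eta^\alpha\mapsto m^r_\alpha(y,0)$ on the polynomials in $\eta$ of degree at most $2$. We let
$W(y)$ be the space of the polynomials which are annihilated by all these $s$ functionals.

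\begin{lemma}\label{lemA}
For generic $y\in Z$, every polynomial in $W(y)$ vanishes at every limit point of the sets $\ve^{-k}p(F_{y,\ve},\ve)$ as $\ve\to0$.
\end{lemma}

\begin{proof}
Let $\eta_0$ be such a limit point. By the curve selection lemma, there is a semialgebraic arc $z(\tau)\in F_{y,\tau^l}$ such that
$\eta(\tau):=\tau^{-j}p(z(\tau),\tau^l)$ tends to $\eta_0$. We have $z(\tau)=\zeta(y,\tau^j\eta(\tau),\tau^l)$, and $Q_q$ vanishes on $\VV$. So
\rf{eqtaylor} gives
$$\sum_{|\alpha|\leq2}Q_{q,\alpha}(y,\tau)\,\eta(\tau)^\alpha=O(\tau^{2j+1}).$$
In the Puiseux series of $\eta(\tau)^\alpha$ we keep only the terms with integer exponent at most $2j$. Since $Q_{q,\alpha}$ is a polynomial in $\tau$,
we obtain a real solution of \rf{eqsystem} at $y$, whose value at $\tau=0$ is $(\eta_0^\alpha)_\alpha$. Thus the evaluation at $\eta_0$ is a linear combination
of the functionals $m^r(y,0)$.
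\end{proof}

The next lemma is the key step. It is here that we let $t\to0$ in \rf{eqformal}.

\begin{lemma}\label{lemB}
For $\lambda$-a.e.\ $y\in Z$ we have $\Pi_y\in W(y)$.
\end{lemma}

\begin{proof}
Let $m$ be one of the solutions $m^r$. Let $\chi$ be a smooth function on $Z_h$ with small compact support, away from the poles of $m$. We will use $m$ and
$\chi$ to build a test measure.

Fix finitely many points $\eta^\nu\in\R^{d-n}$ such that the evaluations at them form a basis of the dual of the polynomials of degree at most $2$. Then
$$m_\alpha(y,\tau)=\sum_\nu\theta_\nu(y,\tau)\,(\eta^\nu)^\alpha,\qquad|\alpha|\leq2,$$
with $\theta_\nu$ smooth. For small $\tau$, let $\xi_{\nu,\tau}$ be the image of the signed measure $\chi\,\theta_\nu(\cdot,\tau)\,\HH^n\rest Z$ under the
map $y\mapsto\zeta(y,\tau^j\eta^\nu,\tau^l)$. It has a smooth density on the manifold
$$\Gamma_{\nu,\tau}=\{z\mbox{ near }\supp\chi:\ p(z,\tau^l)=\tau^j\eta^\nu\},$$
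which depends smoothly on $\tau$. Set $\xi_\tau=\sum_\nu\xi_{\nu,\tau}$. By \rf{eqtaylor} and \rf{eqsystem},
$$\int Q_q(x,\tau^l)\,d\xi_\tau(x)=O(\tau^{2j+1})\qquad\mbox{for all $q\geq1$.}$$
Now we integrate \rf{eqformal} with respect to $\xi_\tau$ and we expand in powers of $\tau$. The coefficient of $\tau^{2j}$ is an entire function of $1/t$, and all its
Taylor coefficients vanish. So it vanishes for all $t>0$. Denote by $[\,\cdot\,]$ the coefficient of $\tau^{2j}$, and set
$$w_\nu(z,\tau,t)=t^{-n/2}\int e^{-|x-z|^2/2t}\,d\xi_{\nu,\tau}(x).$$
By Lemma \ref{lemdistr}, what we have shown is that
\begin{equation}\label{eqtest}
\sum_\nu\bigl[(\wh\mu,\,w_\nu)\bigr]=\bigl[\xi_\tau(\R^d)\bigr]\qquad\mbox{for all $t>0$.}
\end{equation}
The right side does not depend on $t$.

Let us compute the left side as $t\to0$. Let $\rho_\nu(z,\tau)=\dist(z,\Gamma_{\nu,\tau})^2$, which is smooth for $z$ near $\supp\chi$ and $\tau$ small. Take a
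cutoff function $\phi$ supported in a small neighborhood of $\supp\chi$ and equal to $1$ in a smaller one. The function $(1-\phi)w_\nu$ and its
$\tau$-derivatives at $\tau=0$ tend to $0$ in the Schwartz class as $t\to0$. So their contribution to \rf{eqtest} is $o(1)$. For $z\in\supp\phi$, the function
$|x-z|^2$ has a unique, non-degenerate minimum on $\Gamma_{\nu,\tau}$. By the Morse lemma with parameters and Laplace's method,
$$\phi\,w_\nu=e^{-\rho_\nu/2t}\,a_\nu(z,\tau,t),$$
where $a_\nu(\cdot,\cdot,t)$ converges in $C^\infty$ as $t\to0$, and the limit satisfies
$$a_\nu(y,0,0)=(2\pi)^{n/2}\,\chi(y)\,\theta_\nu(y,0)\qquad\mbox{for $y\in Z$.}$$
We write $e^{-\rho/2t}=1-\rho/2t+\rho^2R_t(\rho)$, with $R_t$ smooth. Then
\begin{equation}\label{eqthree}
\bigl[(\wh\mu,\phi\,w_\nu)\bigr]=\bigl[(\wh\mu,a_\nu)\bigr]-\frac1{2t}\,\bigl[(\wh\mu,\rho_\nu a_\nu)\bigr]
+\bigl[(\wh\mu,\rho_\nu^2R_t(\rho_\nu)a_\nu)\bigr].
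\end{equation}

The first term on the right involves only finitely many of the distributions $\mu^{(i)}$, tested against $\tau$-derivatives of $a_\nu$. So it stays bounded as
$t\to0$. For the other two terms, notice that $\rho_\nu$ vanishes to second order on $\Gamma_{\nu,\tau}$. Thus
$$\rho_\nu=\sum_{a,b}\wt\gamma_{ab}(z,\tau)\,(p_a-\tau^j\eta^\nu_a)(p_b-\tau^j\eta^\nu_b),$$
with $(\wt\gamma_{ab})$ smooth and symmetric, and $\wt\gamma_{ab}(y,0)=\gamma_{ab}(y)$ for $y\in Z$. By \rf{eqorder}, $\rho_\nu^2\,\wh\mu$ has no terms of order
smaller than $4j$ in $\tau$. Hence the last term in \rf{eqthree} is zero for every $t$. By \rf{eqorder} and \rf{eqpsi}, near $\supp\chi$ we have
$$\rho_\nu\,\wh\mu=\tau^{2j}\,\Pi_y(\eta^\nu)\,\lambda+\mbox{terms of higher order}.$$
Therefore,
$$\bigl[(\wh\mu,\rho_\nu a_\nu)\bigr]=\int\Pi_y(\eta^\nu)\,a_\nu(y,0,t)\,d\lambda(y).$$
Multiplying \rf{eqtest} by $t$ and letting $t\to0$, we obtain
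$$\int\chi(y)\sum_\nu\theta_\nu(y,0)\,\Pi_y(\eta^\nu)\,d\lambda(y)=0.$$
The sum is the value at $\Pi_y$ of the functional $m(y,0)$. Since $\chi$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lemimprove}]
For generic $y$ and small $\ve$, the sets $\ve^{-k}p(F_{y,\ve},\ve)$ are non-empty and uniformly bounded, and so they have limit points. By Lemmas \ref{lemA} and
\ref{lemB}, for $\lambda$-a.e.\ $y\in Z$ the polynomial $\Pi_y$ vanishes at all these points. From \rf{eqvar} we infer that $\Pi_y(\eta)=|\eta-\psi(y)|_\gamma^2$, and that
\begin{equation}\label{eqlimit}
\max_{z\in F_{y,\ve}}\bigl|\ve^{-k}p(z,\ve)-\psi(y)\bigr|\to0\qquad\mbox{as $\ve\to0$, for $\lambda$-a.e.\ $y\in Z$.}
\end{equation}
If $k$ were not an integer, then $\psi=0$, and so $\Phi_p=o(\ve^k)$ $\lambda$-a.e. This contradicts the definition of $k$, because non-empty open subsets of $Z_h$ have
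positive $\lambda$-measure. Thus $k$ is an integer.

We claim that $\psi$ coincides $\lambda$-a.e.\ on $Z$ with a rational map. The space $W(y)$ is defined by linear equations with coefficients in $\R(Z)$. So the same is true of
the subspace $W^1(y)$ of its affine functions. For $\lambda$-a.e.\ $y$, $W(y)$ contains a polynomial whose quadratic part is $|\eta|_\gamma^2$, namely $\Pi_y$. A linear system
over $\R(Z)$ which is solvable on a set of positive measure is solvable over $\R(Z)$. So there is a polynomial $\Pi^*_y$ with the same quadratic part, whose coefficients are rational
in $y$, which belongs to $W(y)$ for generic $y$. Let $H(y)$ be the common zero set of the functions in $W^1(y)$. For $\lambda$-a.e.\ $y$ we have $\psi(y)\in H(y)$, by Lemma
\ref{lemA} and \rf{eqlimit}. Also, $\Pi^*_y=\Pi_y$ on $H(y)$, because $\Pi^*_y-\Pi_y\in W^1(y)$. Hence $\psi(y)$ is the unique minimizer of $\Pi_y^*$ on the affine space $H(y)$.
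This minimizer is the solution of a linear system with coefficients in $\R(Z)$, and the claim follows.

Write $\psi=R/h'$, where $R$ is a polynomial map and $h'$ is a polynomial which is not identically zero on $Z$, and set
$$p'(z,\ve)=h'(z)\,p(z,\ve)-\ve^kR(z).$$
This is admissible, since $k$ is a positive integer. The fiber $F_{y,\ve}$ shrinks to $y$, and so \rf{eqlimit} gives $\Phi_{p'}(y,\ve)=o(\ve^k)$ for $\lambda$-a.e.\ $y\in Z$.
Thus $k(p')>k$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[\bf Proof of Theorem \ref{teomain}]
Let $Y$ be the set of points at which $V$ has local dimension at most $n$. It is a semialgebraic set of dimension at most $n$.

We apply Lemma \ref{lemfiber} to all the $n$-dimensional components of $\Lambda$. We obtain a set of full $\lambda$-measure, each of whose points has an open neighborhood $O$ in $\R^d$ such that,
for small $\ve$, $V_\ve\cap O$ projects injectively into an $n$-dimensional manifold. Since the projection is semialgebraic, $V_\ve\cap O\subset\ve Y$ for small $\ve$. Given $\delta>0$, take a
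finite union $O'$ of such neighborhoods with $\lambda(\bar B(0,1)\setminus O')<\delta$. Then
$$\limsup_{\ve\to0}\mu_\ve\bigl(B(0,1)\setminus\ve Y\bigr)\leq\limsup_{\ve\to0}\mu_\ve\bigl(\bar B(0,1)\setminus O'\bigr)\leq\delta.$$
That is, $\mu(B(0,r)\setminus Y)=o(r^n)$. The Zariski closure of $Y$ also has dimension at most $n$. Let $A$ be the union of those of its irreducible components which have positive $\mu$-measure. They
have dimension $n$, and $A\subset\Sigma$ by Lemma \ref{lemprop}. This proves (a).

To prove (b), suppose that $\mu(M\cap A)>0$, and take a semialgebraic triangulation of $A$. By the theorem of Borel and Haefliger \cite{BH}, the sum of its $n$-simplices is a cycle
modulo $2$. Since $A$ is closed in $\Sigma$ and $M$ is open in $\Sigma$, this cycle defines a class in the $n$-th Borel-Moore homology group of $M$ with coefficients in $\Z/2\Z$. The set $M$
contains an interior point of some $n$-simplex. By invariance of domain, this simplex is a neighborhood of that point in $M$, and so the class is not zero. As $M$ is a connected manifold, it is the
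fundamental class. So it does not vanish near any point of $M$. Since it is carried by the closed set $A$, we get $M\subset A$.

Finally, let $x_j$ and $y$ be as in (c). Then $y\in\Lambda$. Suppose that $\lambda$ has a flat tangent measure at $y$. Then there is $r>0$ such that $\Lambda\cap B(y,2r)$ lies within distance
$\delta_0r/2$ of an $n$-plane. So, for large $j$, $\Sigma\cap B(x_j,r|x_j|)$ lies within distance $\delta_0r|x_j|$ of an $n$-plane. By Theorem \ref{teoknown} (c), $\Sigma\cap B(x_j,\kappa_0r|x_j|)$ is
contained in a relatively open set $M\subset\Sigma$ homeomorphic to $\R^n$. By (a) and \rf{equnif}, $\mu(M\cap A)>0$ for large $j$. Then $x_j\in A$ by (b), which is a contradiction.
\end{proof}

For the corollary we need to deal with a bounded remainder.

\begin{lemma}\label{lembounded}
If $\Sigma\setminus A$ is bounded, then $\Sigma=V$.
\end{lemma}

\begin{proof}
Fix $x\in V$, and let $T(\rho)=\mu(B(x,\sqrt\rho))-c_0\,\rho^{n/2}$. By Theorem \ref{teoknown} (a), $\Sigma$ is the union of an algebraic set and a compact semianalytic set, and $\mu$ is a multiple of
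$\HH^n\rest\Sigma$. By \cite{CLR}, the volume of the sets in a globally subanalytic family is definable in the o-minimal structure $\R_{\rm an,exp}$. So $T$ changes sign finitely many times.

For $\ve=t^{-1/2}$ we have $t^{-n/2}u(x,t)=e^{-|x|^2/2t}\sum_m\ve^mb_m^\ve(x)$, and $\sum_m\sup_\ve|b_m^\ve(x)|<\infty$. By Theorem \ref{teopreiss}, the expansion of this function as $t\to\infty$ is
$1+\sum_qt^{-q}Q_q(x,1)=1$. This means that
$$\mathcal L(s):=\int_0^\infty e^{-s\rho}\,T(\rho)\,d\rho=O(s^N)\qquad\mbox{as $s\to0$, for every $N$.}$$
Each derivative of $\mathcal L$ is bounded by a negative power of $s$. So, by interpolation, all the derivatives of $\mathcal L$ tend to $0$ as $s\to0$. Choose a non-zero polynomial $P$ such that
$PT\geq0$ a.e. Then $\int e^{-s\rho}PT\,d\rho\to0$ as $s\to0$. By monotone convergence, $T=0$ a.e., and so $x\in\Sigma$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{coromain}]
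In case (a), $\Sigma=A$ by Theorem \ref{teomain} (a) and (b). In case (b), $\Sigma\setminus A$ is bounded by Theorem \ref{teomain} (c), and Lemma \ref{lembounded} applies.
\end{proof}

\section{Uniform measures of codimension two}\label{seccodim2}

In this section $d=n+2$ and $\mu$ is not flat. We write
$$f(x):=u_0(x,1)=e^{-|x|^2/2}g_0(x)=1+q_1(x)+q_2(x)+\cdots,$$
where $q_k=Q_k(\cdot,0)$ is the part of degree $2k$ of $Q_k(\cdot,1)$. Let $B$ be the symmetric matrix such that
$$q_1=-\tfrac12\,b,\qquad b(x)=Bx\cdot x.$$

\begin{lemma}\label{lemcoprime}
The polynomials $q_1$ and $q_2$ are non-zero and have no common factor.
\end{lemma}

\begin{proof}
Denote $\Delta_B=\sum B_{ij}\partial_i\partial_j$. Since $b$ vanishes on $\Lambda$ and $g_0(x)=\int e^{x\cdot z-|z|^2/2}d\lambda(z)$, we have $\Delta_Bg_0=0$. This equation and \rf{eqheat} read
$$\Delta_Bf+2Bx\cdot\nabla f+(\tr B+b)\,f=0,\qquad\Delta f+x\cdot\nabla f+2f=0.$$
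Their terms of degrees $0$ and $2$ give
\begin{equation}\label{eqtraces}
\tr B=\tr B^2=2,\qquad\Delta q_2=2b,\qquad\Delta_Bq_2=2\,|Bx|^2.
\end{equation}
The matrix $B$ is not an orthogonal projection of rank $2$. Otherwise $\Lambda$ would lie in the $n$-plane $\ker B$, and $\mu$ would be flat by Theorem \ref{teoknown} (b). By the first identities in
\rf{eqtraces}, it follows that $B$ has rank at least $3$. So $b$ is irreducible over $\C$, and it is enough to show that it does not divide $q_2$.

Suppose that $q_2(x)=\frac18\,b(x)\,(A'x\cdot x)$ for some symmetric matrix $A'$. We take coordinates in which $B$ is diagonal, with eigenvalues $b_i$, and we let $a_i$ be the diagonal entries of $A'$.
Comparing the coefficients of $x_i^2$ in the last two identities of \rf{eqtraces}, we get
$$a_i\,(2+4b_i)=\alpha\,b_i,\qquad a_i\,(2+4b_i^2)=8b_i^2-\beta\,b_i,$$
where $\alpha=8-\sum a_i$ and $\beta=\sum a_ib_i$. Summing the first equation over $i$ gives $\beta=\alpha-4$. Then, eliminating $a_i$, we find that every non-zero eigenvalue satisfies
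$$\alpha\,(1+b_i+b_i^2)=2\,(1+2b_i)^2,\qquad\mbox{that is,}\qquad\alpha=\frac{8\,(1+2b_i)^2}{3+(1+2b_i)^2}.$$
So $|1+2b_i|$ is the same for all the non-zero eigenvalues. Since $\tr B>0$, there is a positive eigenvalue $s$, say with multiplicity $p$. The only other possible non-zero eigenvalue is $-1-s$, and its
multiplicity is at most $1$ because $\tr B^2=2$.

If $-1-s$ is not an eigenvalue, then $ps=ps^2=2$. So $B$ is a projection of rank $2$, which has been excluded. If it is an eigenvalue, then
$$(p-1)\,s=3\qquad\mbox{and}\qquad p\,s^2+(1+s)^2=2.$$
Hence $s$ is rational and $2s^2+5s-1=0$, which is impossible.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teocodim2}]
The polynomials $Q_1(\cdot,1)$ and $Q_2(\cdot,1)$ vanish on $\Sigma$. By Lemma \ref{lemcoprime}, they have degrees $2$ and $4$ and no common factor. So their common complex zero set has pure dimension $n$, and its
degree is at most $8$ by B\'ezout's theorem. Let $\Sigma'$ be the union of those irreducible components of their real zero set which have positive $\mu$-measure. By Lemma \ref{lemprop}, $\Sigma'\subset\Sigma$.
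Since $\Sigma'$ is closed and has full $\mu$-measure, $\Sigma'=\Sigma$.
\end{proof}

\section{A uniformly distributed measure which is not algebraic}

As in the examples of \cite{KoP} and \cite{Ni2}, the basic fact is Archimedes' formula for the area of a spherical cap.

\begin{proof}[\bf Proof of Theorem \ref{teoexample}]
The points of $S$ are of the form $(v\omega,v)$, with $v\in\Z+\frac12$ and $\omega\in{\mathbb S}^2$. For two such points $x=(v\omega,v)$ and $z=(v'\omega',v')$,
$$|x-z|^2=2(v-v')^2+2vv'(1-\omega\cdot\omega').$$
Thus, for $s>0$, the contribution of the sphere at height $v'$ to $\int e^{-s|x-z|^2}d\sigma(z)$ is
$$2\pi\,v'^2\,e^{-2s(v-v')^2}\int_{-1}^1e^{-2svv'(1-\theta)}\,d\theta
=\frac\pi s\,\frac{v'}v\,\Bigl(e^{-2s(v-v')^2}-e^{-2s(v^2+v'^2)}\Bigr).$$
We sum over $v'\in\Z+\frac12$. The terms coming from the second exponential cancel, because they are odd in $v'$. In the others we set $v'=v+j$, and the part which is odd in $j$ cancels too. We obtain
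$$\int e^{-s|x-z|^2}\,d\sigma(z)=\frac\pi s\sum_{j\in\Z}e^{-2sj^2}.$$
The formula for $\sigma(B(x,r))$ follows from the uniqueness of the Laplace transform.

The measures $E\mapsto\ve^3\sigma(\ve^{-1}E)$ are Riemann sums, in the variable $v$, for the measure $v^2\,dv\,d\omega$ on $X$. So they converge weakly to this measure, which is a multiple of $\HH^3\rest X$.
Finally, each sphere in $S$ is an irreducible algebraic surface. If an algebraic set of dimension $2$ meets it in a set of positive measure, then the sphere is one of its irreducible components, and there are only
finitely many of these.
\end{proof}

\begin{rem}
Let $\sigma'$ be the product of $\sigma$ with the arc length measure on a circle. This is a uniformly distributed measure on a smooth $3$-dimensional submanifold of $\R^6$, and $\sigma'(B(x,r))\approx r^3$ for all
$x\in\supp\sigma'$ and all $r>0$. By the preceding argument, every algebraic set of dimension $3$ has finite $\sigma'$-measure. So Theorem \ref{teomain} fails for uniformly distributed measures even if they are
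Ahlfors-David regular. The exact power in \rf{equnif} cannot be dispensed with.
\end{rem}

\end{document}
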